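\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\od}{od}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[On the ball packings of polygon spaces]{On the ball packings of polygon spaces and of moduli spaces of flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the symplectic ball packing problem for all smooth spaces of $n$--gons in $\R^3$ with $n\geq 6$, and for all smooth moduli spaces of flat $SU(2)$--connections with non-central holonomies on punctured surfaces of Euler characteristic at most $-4$. Finitely many balls of arbitrary sizes embed disjointly exactly when they satisfy the volume inequality, an explicit bound on the largest ball and, in genus zero, an explicit bound on the sum of the two largest. We also treat the moduli space of rank two bundles of odd degree in genus at least $9$. The proofs rest on a packing criterion for convex bodies. It shows as well that in any polarized projective manifold of complex dimension at least $3$, volume is the only obstruction for balls smaller than half the Seshadri constant.
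\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gromov's paper \cite{G85} contains two obstructions to embedding balls which volume does not detect. The non-squeezing theorem limits the size of one ball, and the two-ball theorem limits the sum of two sizes. Write
$$B^{2d}(c)=\Big\{z\in\C^d \ \Big|\ \pi\sum_i|z_i|^2\leq c\Big\}$$
for the closed ball of capacity $c$. A {\bf packing} of a symplectic manifold $(M^{2d},\omega)$ with capacities $c_1\geq\dots\geq c_N>0$ is a collection of disjoint symplectic embeddings of neighborhoods of the balls $B^{2d}(c_j)$. We put $c_2=0$ if $N=1$. Every packing satisfies the {\bf volume inequality}
\begin{equation}\label{volume}
\sum_{j=1}^N\frac{c_j^d}{d!}<\vol M=\int_M\frac{\omega^d}{d!}.
\end{equation}
The ball packing problem asks which capacities occur. For $N=1$ it asks for the {\bf Gromov width} of $M$.

In dimension four the problem has been studied in depth since the work of McDuff--Polterovich \cite{McP94} and Biran \cite{B99}. In higher dimensions, Buse and Hind \cite{BH13} showed that closed rational symplectic manifolds are filled by sufficiently many equal balls. Siegel and Yao \cite{SY} conjectured that packings of a ball of dimension at least six are governed by volume and the two-ball theorem alone, and this was recently proved in \cite{OAI26}.

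For $r\in\R^n_+$ the {\bf polygon space} $\M(r)$ is the symplectic reduction at $0$ of $\prod_j S^2_{r_j}$ by the diagonal action of $SO(3)$, where the $j$-th sphere has symplectic area $4\pi r_j$. The vector $r$ is {\bf generic} if no sum $\sum\pm r_j$ vanishes. Then $\M(r)$, which we assume non-empty, is a closed manifold of dimension $2(n-3)$. Mandini and Pabiniak \cite{MP} conjectured a formula for its Gromov width. They proved it for $n\leq5$, for part of the spaces of $6$--gons, and for projective spaces. We determine all packings.

\begin{theorem}\label{theo:polygons}
Let $n\geq6$ and let $r\in\R_+^n$ be generic. Then $\M(r)$ has a packing with capacities $c_1\geq\dots\geq c_N$ if and only if \eqref{volume} holds and
$$c_1<4\pi\min_j r_j,\qquad c_1+c_2<2\pi\min_j\Big(\sum_{i\neq j}r_i-r_j\Big).$$
\end{theorem}

The case $N=1$ is the conjecture of \cite{MP}. The case $\M(r)=\CP^{n-3}$ corresponds to the conjecture of Siegel and Yao.

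Polygon spaces belong to a larger family. For $\kappa\in(0,1)^n$, $n\geq1$, let $\N_g(\kappa)$ be the moduli space of flat $SU(2)$--connections on a surface of genus $g$ with $n$ punctures whose holonomy around the $j$-th puncture has trace $2\cos\pi\kappa_j$. We give it the Atiyah--Bott form of level one (see Section \ref{sec:spaces}). Call $\kappa$ {\bf generic} if no sum $\sum\pm\kappa_j$ lies in $2\Z$. Then $\N_g(\kappa)$, again assumed non-empty, is a closed connected manifold of dimension $2(3g-3+n)$. For $I\subset\{1,\dots,n\}$ put
$$D_I(\kappa)=\sum_{j\in I}(1-\kappa_j)+\sum_{j\notin I}\kappa_j,$$
and define
$$\delta(\kappa)=\min_j\min\{\kappa_j,1-\kappa_j\},\qquad \gamma(\kappa)=\frac12\min_{|I|\text{ odd}}\big(D_I(\kappa)-1\big).$$

\begin{theorem}\label{theo:flat}
Let $n\geq 1$ and $2g+n\geq6$, and let $\kappa$ be generic. Then $\N_g(\kappa)$ has a packing with capacities $c_1\geq\dots\geq c_N$ if and only if \eqref{volume} holds, $c_1<\delta(\kappa)$, and, in the case $g=0$, also $c_1+c_2<\gamma(\kappa)$.
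\end{theorem}

Let $\N_g$ be the moduli space of stable rank two bundles with fixed determinant of odd degree on a curve of genus $g$. At level one, $2[\omega]$ generates $H^2(\N_g;\Z)$.

\begin{theorem}\label{theo:closed}
For $g\geq5$ the Gromov width of $\N_g$ is $1$. For $g\geq9$ the space $\N_g$ has a packing with capacities $c_1\geq\dots\geq c_N$ if and only if \eqref{volume} holds and $c_1<1$.
\end{theorem}

\begin{remark}
Theorem \ref{theo:polygons} fails for $n=5$, since conics give a further obstruction to packing $\CP^2$ by five balls. We do not settle the remaining cases of positive genus in Theorems \ref{theo:flat} and \ref{theo:closed}, and the bounds on $g$ in the latter are not claimed to be optimal.
\end{remark}

All our packings come from one criterion. For a convex body $\Delta\subset\R^d$ let $U(\Delta)=\Int\Delta\times\T^d$, where $\T=\R/\Z$, with the form $\sum dx_i\wedge d\theta_i$.

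\begin{theorem}\label{theo:toric}
Let $d\geq3$, let $v_1,\dots,v_d\in\Z^d$ be linearly independent, and put
$$T=\conv\{0,\ v_1+v_2,\ v_1+v_3,\ v_2+v_3\}.$$
Let $a\geq b\geq0$. Suppose that the convex body $\Delta$ contains a translate of each of the sets
$$a[0,v_1],\ \dots,\ a[0,v_d],\qquad bT+(a-b)[0,v_1].$$
If $c_1<a$, $c_j<b$ for $2\leq j\leq N$, and $\sum c_j^d/d!<\vol\Delta$, then $U(\Delta)$ has a packing with capacities $c_1\geq\dots\geq c_N$.
\end{theorem}

The translates need not meet, and they may occupy an arbitrarily small part of $\Delta$. Nevertheless the whole volume of $\Delta$ becomes available. This has the following general consequence.

\begin{theorem}\label{theo:projective}
Let $L$ be an ample line bundle on a projective manifold $X$ of complex dimension $d\geq3$, let $\omega\in c_1(L)$ be a K\"ahler form, and let $\varepsilon$ be the Seshadri constant of $L$ at some point. If \eqref{volume} holds and $c_1+c_2<\varepsilon$, then $(X,\omega)$ has a packing with capacities $c_1\geq\dots\geq c_N$. In particular, $N$ equal balls fill an arbitrarily large fraction of $X$ whenever $N\geq 2^dL^d/\varepsilon^d$.
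\end{theorem}

By the two-ball theorem both bounds are sharp for $\CP^d$.

The main tool is a discovery of \cite{OAI26}: in a fibration over a surface with a handle, base area can be moved from one part of the fiber to another. There it is applied to explicit models of a ball and of a shell. To apply it to an arbitrary convex body, we observe that Laurent polynomials supported in $T$ cut out a curve of positive genus, and we degenerate the torus to the normal bundle of that curve. The degeneration follows Ito \cite{I14}, Kaveh \cite{K19} and Witt Nystr\"om \cite{WN}, who degenerate to the tangent space at a point. We then find the required sets in the moment polytopes of the Goldman flows. The matching obstructions come from the argument of Koll\'ar \cite{Ko98} and Ruan \cite{R99}.

{\bf Organization.}
Section \ref{sec:tools} sets up the techniques for constructing and obstructing packings, and Section \ref{sec:spaces} recalls what we need about the moduli spaces. Theorems \ref{theo:toric} and \ref{theo:projective} are proved in Section \ref{sec:toric}. Section \ref{sec:punctured} deals with punctured surfaces and polygons, and Section \ref{sec:closed} with closed surfaces.

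\section{Ball packings}\label{sec:tools}

\subsection{Techniques for constructing packings.}
On $\C^m$ we use the moment map $\mu=(p_1,\dots,p_m)$, $p_i=\pi|w_i|^2$, and the form $\omega_0=\sum dp_i\wedge d\theta_i$. Functions of $p$ are regarded as functions on $\C^m$ and are called {\bf toric}. We write $|p|=\sum p_i$ and $S(c)=\{p\geq0\mid |p|\leq c\}$. A {\bf down-closed polytope} is a compact set
$$\Delta=\{p\in\R^m_{\geq0}\mid \ell_\nu(p)\leq1\text{ for all }\nu\},$$
where the finitely many linear forms $\ell_\nu$ have non-negative coefficients. Its {\bf outer faces} are given by $\ell_\nu=1$. For a continuous concave function $h$ on $\Delta$, let $R_ih$ be its non-increasing rearrangement along the segments parallel to the $i$-th axis, and put $R=R_m\cdots R_1$. We quote two results, with the signs of all functions reversed.

\begin{lemma}\cite[Section 2]{OAI26}\label{lem:OAI}
Let $\Delta$ be a down-closed polytope and $V=\mu^{-1}(\Delta)$.
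\begin{itemize}
\item[(i)] If $h$ is continuous and concave on $\Delta$, then $Rh$ is continuous, concave and non-increasing in each variable. For every $\eta>0$ there is a Hamiltonian diffeomorphism $\varphi$ of $V$ with $h\circ\varphi\geq Rh-\eta$.
\item[(ii)] Let $P$ be continuous and concave on $\Delta$, with $\int_\Delta P>0$ and $\inf_{\Delta\setminus\tau\Delta}P>0$ for some $\tau<1$. Then there are a smooth toric function $h_0$ and a Hamiltonian isotopy $\varphi_t$ of $V$, starting at the identity, such that $(h_0+P)\circ\varphi_1>h_0$. The generating Hamiltonians Poisson commute with $\ell_\nu$ near the corresponding outer face, uniformly in $t$.
\end{itemize}
\end{lemma}

Let $\Sigma$ be a compact connected oriented surface with non-empty boundary, and let $F\subset\C^m$ be open. A one-form $\alpha$ on $\Sigma\times F$ is {\bf horizontal} if it vanishes on vectors tangent to $F$. Put $\Omega_\alpha=\omega_0+d\alpha$. If $\alpha$ has toric coefficients, it is a family $\alpha_p$ of one-forms on $\Sigma$, and
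$$\Omega_\alpha^{m+1}=(m+1)\,\omega_0^m\wedge d_\Sigma\alpha_p.$$
We call such an $\alpha$ {\bf positive} if $d_\Sigma\alpha_p>0$ for all $p$.

\begin{lemma}\label{lem:moser}
Let $\alpha^\tau$ be a path of horizontal forms, independent of $\tau$ near $\partial\Sigma\times F$, with all $\Omega_{\alpha^\tau}$ symplectic. These symplectic forms are isomorphic in each of the following cases:
\begin{itemize}
\item[(a)] $F$ is torus invariant and the $\alpha^\tau$ are toric;
\item[(b)] $F$ is the interior of $V$ as above and, on a fixed collar of each outer face, the $\alpha^\tau$ are invariant under the flow of $\ell_\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
Moser's vector field $Y$ is defined by $\iota_Y\Omega_{\alpha^\tau}=-\partial_\tau\alpha^\tau$ and vanishes near $\partial\Sigma\times F$. Let $\ell$ be a linear function of $p$, with Hamiltonian vector field $X_\ell$. Where $\alpha^\tau$ is invariant under $X_\ell$ we have $\iota_{X_\ell}d\alpha^\tau=0$, and hence $d\ell(Y)=\pm\partial_\tau\alpha^\tau(X_\ell)=0$. In both cases the trajectories of $Y$ therefore stay in compact sets.
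\end{proof}

\begin{lemma}\label{lem:extend}
Let $W$ be a compact connected oriented surface. A positive family $\beta_p$ given near $\partial W$, with $\int_{\partial W}\beta_p>0$, agrees near $\partial W$ with a positive family on $W$.
\end{lemma}

\begin{proof}
Fix $p$ and extend $\beta_p$ arbitrarily. Choose an area form which agrees with $d\beta_p$ near $\partial W$ and has the same integral. The difference has a primitive supported in the interior, and adding it solves the problem for this $p$. Positivity is an open and convex condition, so cut-off functions near $\partial W$ and a partition of unity in $p$ give the family.
\end{proof}

The next proposition is a version of the surface packing lemma of \cite[Section 3]{OAI26} for the fiber $D\times\T^m$ with $D$ an arbitrary convex set. The way the handle is used comes from there.

\begin{proposition}\label{prop:handle}
Let $D\subset\R^m$ be bounded, open and convex, and let $A>0$ be a concave function on $D$. Suppose that $\Sigma$ has positive genus and that $\alpha_p$, $p\in D$, is a positive family with $\int_\Sigma d\alpha_p>A(p)$. If $D$ contains a translate of $S(c_1)$ and
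$$\upsilon:=\sum_j\frac{c_j^{m+1}}{(m+1)!}<\int_DA,$$
then $(\Sigma\times D\times\T^m,\Omega_\alpha)$ has a packing with capacities $c_1\geq\dots\geq c_N$.
\end{proposition}

\begin{proof}
Let $\Sigma_0\subset\Int\Sigma$ be a one-holed torus, with a Liouville form $\lambda$ of total area $1$. For a smooth function $B>0$ on $F$ write $X(F,B)=(\Sigma_0\times F,\Omega_{B\lambda})$.

\emph{Step 1. A down-closed fiber.}
Translate $D$ into the open positive orthant, so that $D\times\T^m=\mu^{-1}(D)$. Approximating from inside, choose a piecewise linear concave function $\tilde A$ on $\R^m$ such that $D_1=\{\tilde A>0\}$ is relatively compact in $D$ and contains a translate of $S(c_1)$, $\tilde A<A$ on $D_1$, and $\int_{D_1}\tilde A>\upsilon$. Take a smooth function $B_1$ on $D_1$ with $\tilde A<B_1<A$. By Lemma \ref{lem:extend} for $\Sigma\setminus\Int\Sigma_0$, there is a positive family equal to $B_1\lambda$ on $\Sigma_0$ and to $\alpha$ near $\partial\Sigma$. Join it to $\alpha$ linearly. Lemma \ref{lem:moser}(a) then embeds $X(\mu^{-1}(D_1),B_1)$ in our manifold.

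Rearrange $\tilde A$ on a large simplex containing $D$. The function $R\tilde A$ has the same distribution as $\tilde A$. It is positive on $S(c_1)$, because $R_i$ moves a simplex on which a function is positive to the hyperplane $p_i=0$. Hence there are $\eta>0$, $\tau_0<1$ and a down-closed polytope $\Delta$ such that $A_0=R\tilde A-2\eta$ is positive on $\Delta$, $\int_\Delta A_0>\upsilon$, and $S(c_1)\subset\tau_0\Delta$. Let $F$ be the interior of $\mu^{-1}(\Delta)$, and choose a smooth toric function $B$ with $A_0<B<A_0+\eta$.

Lemma \ref{lem:OAI}(i) gives $\varphi$ with $\tilde A\circ\varphi\geq A_0+\eta$ on $F$. So $\varphi(F)\subset\mu^{-1}(D_1)$ and $B_1\circ\varphi>B$. If $Z_t$ denotes the Liouville flow of $\lambda$, then
$$(y,w)\longmapsto\big(Z_{t(w)}(y),\varphi(w)\big),\qquad t=\log\frac{B}{B_1\circ\varphi}<0,$$
embeds $X(F,B)$ symplectically in $X(\mu^{-1}(D_1),B_1)$. It remains to pack $X(F,B)$.

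\emph{Step 2. The handle.}
Put $H_j=\max\{c_j-|p|,0\}$. These functions are convex and $\sum\int_\Delta H_j=\upsilon$. Thus Lemma \ref{lem:OAI}(ii) applies to $P=A_0-\sum H_j$ and gives $h_0$ and $\varphi_t$. Choose a smooth toric $h_1<h_0+P$ with $h_1\circ\varphi_1>h_0$. Then $B-(h_1-h_0)>\sum H_j$ on $\Delta$. So there are smooth toric functions $H_j^+>H_j$ and a constant $0<\epsilon<\min B$ with
\begin{equation}\label{room}
B-(h_1-h_0+\epsilon)-\sum_jH_j^+>0.
\end{equation}

Take a non-separating annulus $\mathcal R=[0,1]\times\T$ in $\Int\Sigma_0$, with oriented coordinates $(s,\theta)$. Take also disjoint discs $W_j\cong\{\pi|y|^2\leq1\}$ away from it, with standard Liouville form $\lambda_0$. By Lemma \ref{lem:extend} there is a positive family $\alpha'$ equal to $B\lambda$ near $\partial\Sigma_0$ and to $\epsilon s\,d\theta$ on $\mathcal R$. By the same lemma and \eqref{room}, there is a positive family $\alpha''$ on $\Sigma_0\setminus\Int\mathcal R$ which equals $B\lambda$ near $\partial\Sigma_0$, equals $(\epsilon s+h_i)\,d\theta$ near the circle $s=i$ for $i=0,1$, and equals $H_j^+\lambda_0$ on $W_j$.

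Let $\chi\colon[0,1]\to[0,1]$ be smooth and non-decreasing, equal to $0$ near $0$ and to $1$ near $1$. Let $K^\tau_s$ generate the isotopy $s\mapsto\varphi_{\tau\chi(s)}$, with the convention $\iota_X\omega_0=dK$ and with $K^\tau_s=0$ where $\tau\chi'(s)=0$. Put
$$G_s=h_0+\chi(s)\,(h_1\circ\varphi_1-h_0),$$
so that $\partial_sG_s\geq0$. We deform $B\lambda$ in three stages.
\begin{enumerate}
\item Pass linearly from $B\lambda$ to $\alpha'$.
\item Keep $\alpha'$ outside $\mathcal R$, and use $K^\tau_s\,ds+\epsilon s\,d\theta$ on $\mathcal R$.
\item Use $(1-\tau)\alpha'+\tau\alpha''$ outside $\mathcal R$, and
$K^1_s\,ds+\big(\epsilon s+\tau\,G_s\circ\varphi_{\chi(s)}^{-1}\big)\,d\theta$
on $\mathcal R$.
\end{enumerate}
The formulas match near $\partial\mathcal R$. Over $\mathcal R$, pull back by $(s,\theta,w)\mapsto(s,\theta,\varphi_{\tau\chi(s)}(w))$ in stage (2), and by the same map with $\tau=1$ in stage (3). The two-forms become
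$$\omega_0+\epsilon\,ds\wedge d\theta\qquad\text{and}\qquad\omega_0+d\big((\epsilon s+\tau G_s)\,d\theta\big),$$
which are symplectic since $\partial_s(\epsilon s+\tau G_s)>0$. Elsewhere the one-forms are positive. Near each outer face all coefficients commute with $\ell_\nu$. By Lemma \ref{lem:moser}(b), the final form is isomorphic to that of $X(F,B)$.

For the final form, the map $(y,w)\mapsto\big(\sqrt{H_j^+}\,y,w\big)$ identifies $W_j\times F$ symplectically with $\{\pi|y|^2\leq H_j^+\}\subset\C\times F$. This set contains $B^{2m+2}(c_j)$ in its interior.
\end{proof}

We normalize $d^c$ by $d^c\log|w|^2=d\theta$. The following form of Moser's argument will be used twice. It holds because the Moser vector field tends to zero with $d^c(u_i-u)$.

\begin{lemma}\label{lem:local}
Let $u_i\to u$ in $C^\infty$ on an open set $O$ of a complex manifold, with $dd^cu>0$. For each compact $K\subset O$ and all large $i$, a neighborhood of $K$ with the form $dd^cu$ embeds symplectically in $(O,dd^cu_i)$.
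\end{lemma}

\subsection{Techniques for finding obstructions.}
Part (i) below is known, see \cite{BCF}. Both parts follow from the argument of \cite{Ko98,R99}.

\begin{proposition}\label{prop:curves}
Let $X$ be a projective manifold with a K\"ahler form $\omega$, and consider a packing of $X$.
\begin{itemize}
\item[(i)] If a very general point lies on a rational curve of area at most $\tau$, then $c_1<\tau$.
\item[(ii)] If a very general pair of points lies on an irreducible rational curve of area at most $\tau$, then $c_1+c_2<\tau$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\tau_1$ be the least area of a rational curve through a very general point. In (ii) we may assume $N\geq2$ and, granting (i), that $\tau<2\tau_1$. Fix one, respectively two, very general points. Let $\beta$ be the class of an irreducible rational curve of least area through them.

Every genus zero stable map of class $\beta$ through these points has a single non-constant component, which is birational onto its image. In (i) this follows from minimality. In (ii) the inequality $\omega(\beta)<2\tau_1$ forces both points onto one component, and minimality applies again. Since the points are very general, such a map $f$ satisfies $H^1(f^*TX(-1))=0$, respectively $H^1(f^*TX(-2))=0$ \cite[Chapter 4]{D01}. So the space of these stable maps is non-empty, compact and smooth of the expected complex dimension, say $e$. It maps finite-to-one to the Chow variety, on which meeting a linear section of codimension two is an ample condition. Imposing $e$ such conditions therefore gives a positive Gromov--Witten invariant with one, respectively two, point insertions.

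Take a compatible almost complex structure which is standard on slightly enlarged balls. There is a holomorphic curve of class $\beta$ through the center of the first ball, respectively the centers of the first two. The monotonicity inequality for its area gives the claim.
\end{proof}

\section{Polygon spaces and flat connections}\label{sec:spaces}

We recall two standard descriptions of $\N_g(\kappa)$. Either one fixes the level one normalization of $\omega$.

\subsection{Goldman action}\label{sec:goldman}
A pants decomposition has a dual trivalent graph $\Gamma$, with $n$ legs and a set $E$ of $3g-3+n$ inner edges. Label the legs by $\kappa$. Label $e\in E$ by the number $x_e\in[0,1]$ for which the holonomy along the corresponding curve has trace $2\cos\pi x_e$. Put
$$\cT=\conv\{(0,0,0),(1,1,0),(1,0,1),(0,1,1)\}=\{y\in\R^3\mid D_I(y)\geq1\text{ for }|I|\text{ odd}\}.$$
The image of $(x_e)\colon\N_g(\kappa)\to\R^E$ is the polytope $\Delta_\Gamma(\kappa)$ of those $x$ for which the three labels at each vertex lie in $\cT$. The functions $x_e$ generate Goldman's twist flows. Over $\Int\Delta_\Gamma(\kappa)$ they give a free torus action whose orbits are the fibers. The weight lattice $\Lambda$ of this torus consists of the vectors in $\Z^E$ with even sum at each vertex \cite{Go86,JW92,JW94,MW}. Thus, when the interior is non-empty, $\N_g(\kappa)$ contains $U(\Delta_\Gamma(\kappa))$, formed with respect to $\Lambda$, as a subset of full volume. Note that $2\Z^E\subset\Lambda$.

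The same description holds for $\N_g$, with a graph without legs. The only change is that at one vertex $\cT$ is replaced by the convex hull of the four points of $\{0,1\}^3$ with odd sum \cite{Do93,JW94}.

For small $r$, the space $\M(r)$ is symplectomorphic to $\N_0(4\pi r)$, and the bending flows correspond to the Goldman flows \cite{J94,NU15}.

\subsection{Parabolic bundles}\label{sec:parabolic}
Fix a complex curve $Y$ of genus $g$ with marked points $y_1,\dots,y_n$. A parabolic bundle is a rank two bundle $\mathcal E$ with a line $l_j\subset\mathcal E_{y_j}$ for each $j$. For a line subbundle $\mathcal L$ put $J=\{j\mid \mathcal L_{y_j}=l_j\}$ and
\begin{equation}\label{stability}
e(\mathcal L)=\deg\mathcal E-2\deg\mathcal L-|J|,\qquad \sigma(\mathcal L)=e(\mathcal L)+D_J(\kappa).
\end{equation}
The parabolic bundle is stable if $\sigma(\mathcal L)>0$ for all $\mathcal L$. By Mehta--Seshadri \cite{MS80}, $\N_g(\kappa)$ is the projective moduli space of stable parabolic bundles with trivial determinant. The form $\omega$ is K\"ahler and represents the parabolic determinant class \cite{BR93}. Explicitly, a family $\mathcal E$ of stable parabolic bundles parametrized by $\CP^1$ has area
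\begin{equation}\label{area}
\int_{\CP^1\times Y}\Big(c_2(\mathcal E)-\frac14c_1(\mathcal E)^2\Big)+\frac12\sum_j\kappa_j\,(l_j\cdot l_j).
\end{equation}
Here $l_j\cdot l_j$ is the self-intersection of the section $l_j$ of the ruled surface $\mathbb P(\mathcal E|_{\CP^1\times y_j})$. The formula passes from rational to real $\kappa$ because $[\omega]$ is affine in $\kappa$ on each chamber.

An elementary transformation at $y_j$ replaces $\kappa_j$ by $1-\kappa_j$ and changes $\deg\mathcal E$ by one. It preserves stability, $\delta(\kappa)$ and \eqref{area}. An even number of such transformations preserves $\gamma(\kappa)$ too, and after tensoring with a line bundle the determinant is again trivial.

\section{Toric domains and projective manifolds}\label{sec:toric}

\subsection{Proof of Theorem \ref{theo:toric}}
The midpoints of two opposite edges of $T$ differ by $v_1$, so $T$ contains a translate of $[0,v_1]$. It follows that if $a$ and $b$ are decreased, keeping $a\geq b$, then the sets in the hypothesis fit in the interior of $\Delta$. We may therefore assume that $a$ and $b$ are rational, and that rational translates of these sets lie in the interior of a rational polytope $\Delta_0\subset\Int\Delta$ with
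\begin{equation}\label{remaining}
\upsilon:=\sum_{j\geq2}\frac{c_j^d}{d!}<\vol\Delta_0-\frac{a^d}{d!}.
\end{equation}
Choose also a rational polytope $\Delta_1\subset\Delta$ containing $\Delta_0$ in its interior.

Let $t$ be the coordinate on $(\C^*)^d$, let $\mathbf 1=(1,\dots,1)$, and put $z_j=t^{v_j}$. The integer $k$ will always be sufficiently divisible. Let $V_k$ be the space of Laurent polynomials with exponents in $k\Delta_0$ which vanish to order at least $ka$ at $\mathbf 1$. It contains a monomial multiple of each $(z_j-1)^{ka}$. So its common zeros lie in the finite set $Z=\{z_1=\dots=z_d=1\}$.

We first place the largest ball.

\begin{lemma}\label{lem:first}
Let $(s_i)$ be any basis of $V_k$ and $u=\frac1k\log\sum|s_i|^2$. Let $K\subset(\C^*)^d\setminus Z$ be a compact set on which $dd^cu>0$. Then $B^{2d}(c_1)$ and a neighborhood of $K$, with the form $dd^cu$, embed disjointly in $U(\Delta)$.
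\end{lemma}

\begin{proof}
Take a small closed ball $O$ around $\mathbf 1$ which misses $K$ and the other points of $Z$. On it $u\leq a\log|t-\mathbf 1|^2+O(1)$. Fix $a'\in(c_1,a)$ and put
$$u^\tau=a'\log(|t-\mathbf 1|^2+\tau)-C_0,\qquad 0<\tau\leq1.$$
For $C_0$ large, $u^\tau<u-1$ near $\partial O$. On a smaller closed ball $O'$, whose radius $\varrho$ is independent of $\tau$, we have $u^\tau>u+1$. Replace $u$ on $O$ by a regularized maximum of $u$ and $u^\tau$, and call the result $u'$. Then $(O',dd^cu')$ is a symplectic ball of capacity $a'\varrho^2/(\varrho^2+\tau)$. Fix $\tau$ so that this exceeds $c_1$.

Let $\psi=\frac1k\log\sum_{\xi\in k\Delta_1\cap\Z^d}|t^\xi|^2$. Then $((\C^*)^d,dd^c\psi)\cong U(\Delta_1)$, and $u'-\psi\to-\infty$ at infinity. For $C_1$ large, a regularized maximum $u''$ of $u'$ and $\psi-C_1$ is smooth and plurisubharmonic. It equals $u'$ near $K\cup O'$ and equals $\psi-C_1$ outside a compact set. For $0<\eta<1$ the form $dd^c((1-\eta)u''+\eta\psi)$ is K\"ahler, and it is isomorphic to $dd^c\psi$ by a compactly supported Moser isotopy. Let $\eta\to0$ and apply Lemma \ref{lem:local} to $K\cup O'$.
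\end{proof}

This proves the theorem for $N=1$, so assume $N\geq2$. Put $m=d-1$ and
$$f_1=z_1z_3-2z_1z_2+1,\qquad f_2=z_2z_3-3z_1z_2+2,\qquad f_j=z_{j+1}-1\quad(3\leq j\leq m).$$
All $f_j$ vanish on $Z$, and the exponents of $f_1$ and $f_2$ lie in $T$. The map $(z_1z_2,z_1z_3,z_2z_3,z_4,\dots,z_d)$ is a finite covering of $(\C^*)^d$. So $(z_1z_2,f_1,\dots,f_m)$ are local coordinates everywhere, and $\{f_1=\dots=f_m=0\}$ is a smooth curve. Let $C$ be one of its components. On $C$ the function $s=z_1z_2-1$ is non-constant, and
$$z_1^2=\frac{(1+s)(1+2s)}{1+3s}.$$
This equation defines a curve of genus one. Hence {\it $C$ has positive genus}, and $z_1$ is non-constant on it.

Using these coordinates, parametrize a neighborhood of any compact part of $C$ by a holomorphic embedding $\Phi(y,w)$, with $y\in C$ and $w\in\C^m$ small, such that $f_j\circ\Phi=w_j$ and $z_1z_2$ does not depend on $w$. A non-zero Laurent polynomial $f$ has an expansion $\sum_\xi f_{(\xi)}(y)w^\xi$ whose coefficients are regular functions on $C$. Fix $y_0\in C$, with local coordinate $\zeta=s-s(y_0)$. Define
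$$\nu(f)=(\operatorname{ord}_{y_0}f_{(\xi)},\,\xi)\in\Z\times\Z^m,$$
where $\xi$ is the lexicographically least index with $f_{(\xi)}\neq0$. This is the exponent of a lowest monomial of $f$ in the coordinates $(\zeta,w)$. So $\nu$ is additive on products, and $\mathcal A_k=\nu(V_k\setminus0)$ has $\dim V_k$ elements. Let $P_k=\frac1k\conv\mathcal A_k$, and let $D_k\subset\R^m$ be the interior of its projection.

\begin{lemma}\label{lem:body}
For suitable $k$ we have $\vol P_k>\upsilon$, the set $D_k$ contains a translate of $S(c_2)$, and two elements of $\mathcal A_k$ have the same projection.
\end{lemma}

\begin{proof}
The space $V_k$ contains monomial multiples of
$$(z_1-1)^{ka},\qquad f_j^{kb}(z_1-1)^{k(a-b)}\ \ (j=1,2),\qquad f_j^{ka}\ \ (j\geq3).$$
Since $z_1-1$ does not vanish identically on $C$, the projection of $P_k$ contains $S(b)$. As $c_2<b$, the second claim follows.

A translate of $a[0,v_1]$ lies in $\Int\Delta_0$. So for large $k$ some monomial multiple $f$ of $(z_1-1)^{ka}$ lies in $V_k$ together with $f\zeta,ff_1,\dots,ff_m$. This gives the third claim, and shows that some $P_{k_0}$ has interior points. For multiples $k$ of $k_0$ we have $P_k\supset P_{k_0}$. Hence $kP_k+[0,1]^d$ lies in a translate of $(1+O(1/k))\,kP_k$, and
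$$(1+O(1/k))\,k^d\vol P_k\ \geq\ \dim V_k\ \geq\ \#(k\Delta_0\cap\Z^d)-\binom{ka+d-1}{d}.$$
The first claim now follows from \eqref{remaining}.
\end{proof}

Fix such a $k$. Choose a basis $s_i$ of $V_k$ with distinct values $\nu(s_i)=(\beta_i,\xi_i)$. Write the leading terms as $g_i(y)w^{\xi_i}$, normalized so that $g_i=\zeta^{\beta_i}+\cdots$ at $y_0$. Choose a pair $i\neq i'$ with $\xi_i=\xi_{i'}$. Let $C^\circ$ be obtained from $C$ by removing the zeros of all the leading coefficients and the critical points of the non-constant function $g_i/g_{i'}$. For $\eta>0$ put
$$u_\eta=\frac1k\log\sum_i\eta^{-2\beta_i}\,|g_i(y)|^2\,|w^{\xi_i}|^2\qquad\text{on }C^\circ\times(\C^*)^m.$$
The $\xi_i$ affinely span $\R^m$. So the functions $g_iw^{\xi_i}$ define an immersion into projective space, and $dd^cu_\eta$ is K\"ahler.

\begin{lemma}\label{lem:degenerate}
A neighborhood of any compact subset of $(C^\circ\times(\C^*)^m,dd^cu_\eta)$ embeds in $U(\Delta)$, disjointly from a ball of capacity $c_1$.
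\end{lemma}

\begin{proof}
Choose rapidly decreasing positive integers $\lambda_1,\dots,\lambda_m$, so that $\langle\lambda,\xi\rangle>\langle\lambda,\xi_i\rangle$ whenever $\xi\in\Z^m_{\geq0}$ is lexicographically greater than $\xi_i$. Put $\Phi_\epsilon(y,w)=\Phi(y,\epsilon^{\lambda_1}w_1,\dots,\epsilon^{\lambda_m}w_m)$. On a given relatively compact set and for small $\epsilon$, this is an embedding whose image misses $Z$. Moreover
$$\epsilon^{-\langle\lambda,\xi_i\rangle}\,s_i\circ\Phi_\epsilon\longrightarrow g_i(y)\,w^{\xi_i}\qquad(\epsilon\to0).$$
So the potentials of the bases $\eta^{-\beta_i}\epsilon^{-\langle\lambda,\xi_i\rangle}s_i$, pulled back by $\Phi_\epsilon$, converge to $u_\eta$ in $C^\infty$. Apply Lemma \ref{lem:local} and then Lemma \ref{lem:first}.
\end{proof}

It remains to pack the other balls into this model. For fixed $y$, the functions $p_j=\partial u_\eta/\partial\log|w_j|^2$ and the angles $\theta_j$ identify $(\C^*)^m$ with $D_k\times\T^m$. In these coordinates $d^cu_\eta=\sum p_j\,d\theta_j+\alpha_p$, where $\alpha_p$ is a family of one-forms on $C^\circ$. Thus $dd^cu_\eta=\Omega_\alpha$, and $\alpha$ is positive.

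Let $A(p)$ be the length of the chord of $P_k$ over $p\in D_k$. This function is concave, with integral $\vol P_k$. Choose a convex open set $D$, relatively compact in $D_k$ and containing a translate of $S(c_2)$, and $\epsilon>0$, such that $A>\epsilon$ on $D$ and $\int_D(A-\epsilon)>\upsilon$. Substitute $\zeta=\eta\zeta'$. As $\eta\to0$, the function $u_\eta$ converges locally in $C^\infty$ to the toric potential
$$\frac1k\log\sum_i|\zeta'|^{2\beta_i}|w^{\xi_i}|^2,$$
whose moment image is $\Int P_k$. For this limit, the $d\alpha_p$--area of the annulus $\{1/\varrho\leq|\zeta'|\leq\varrho\}$ is the increase of the first moment coordinate across it. This tends to $A(p)$ as $\varrho\to\infty$, uniformly on $\overline D$. So we can fix $\varrho$, and then $\eta$, such that the annulus lies in $C^\circ$ and has area greater than $A(p)-\epsilon$ for all $p\in\overline D$.

Let $\Sigma\subset C^\circ$ be a compact connected subsurface of positive genus containing the annulus. Proposition \ref{prop:handle} packs the balls of capacities $c_2,\dots,c_N$ into $\Sigma\times D\times\T^m$. Lemma \ref{lem:degenerate} completes the proof. \qed

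\subsection{Proof of Theorem \ref{theo:projective}}
Let $\Delta$ be the Okounkov body of $L$ for the degree-lexicographic order at the given point. It has volume $L^d/d!$ and contains the standard simplex of size $\varepsilon$. Every relatively compact open subset of $U(\Delta)$ embeds symplectically in $(X,\omega)$ \cite[Theorem A and Section 1.1]{WN}. Choose $a>c_1$ and $b>c_2$ with $a\geq b$ and $a+b\leq\varepsilon$, and let the $v_j$ be the standard basis. The simplex of size $a+b$ contains all the sets in Theorem \ref{theo:toric}, which gives the packing. If $N\geq2^dL^d/\varepsilon^d$, the volume inequality for $N$ equal balls implies $2c_1<\varepsilon$. \qed

\section{Ball packings for punctured surfaces}\label{sec:punctured}

\subsection{Lower bounds}
For $y\in[0,1]^q$ let $\ev(y)$ and $\od(y)$ be the minima of $D_I(y)$ over the sets $I$ of even and of odd cardinality. Thus $\od(y)=1+2\gamma(y)$. An even set and an odd set differ in at least one index, so
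\begin{equation}\label{evod}
\ev(y),\ \od(y)\geq q\,\delta(y),\qquad \ev(y)+\od(y)\geq1+2(q-1)\,\delta(y).
\end{equation}
For a concatenation we have
\begin{equation}\label{concat}
\od(y',y'')=\min\{\ev(y')+\od(y''),\ \od(y')+\ev(y'')\}.
\end{equation}
In particular, $(y_1,y_2,s)\in\cT$ if and only if $1-\od(y_1,y_2)\leq s\leq\ev(y_1,y_2)$.

The first lemma merges two legs into one without losing the relevant bounds.

\begin{lemma}\label{lem:merge}
Let $y=(y',y'')\in[0,1]^2\times[0,1]^{q-2}$ satisfy $\delta(y)\geq a$ and $\gamma(y)\geq c$, where $0\leq2c\leq(q-3)a$. Then there is an $s$ with $(y',s)\in\cT$, $\delta(s,y'')\geq a$ and $\gamma(s,y'')\geq c$.
\end{lemma}

\begin{proof}
Write $\ev'$, $\od'$, $\ev''$, $\od''$ for the values at $y'$ and $y''$. We need
$$\max\{a,\ 1-\od',\ 1-\od''+2c\}\leq s\leq\min\{1-a,\ \ev',\ \ev''-2c\}.$$
We have $a\leq\frac12$, and \eqref{evod} and \eqref{concat} give
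\begin{gather*}
\ev',\od'\geq a,\qquad \ev'',\od''\geq a+2c,\qquad \ev'+\od'\geq1,\\
\ev''+\od''\geq1+4c,\qquad \ev'+\od'',\ \od'+\ev''\geq1+2c.
\end{gather*}
These nine inequalities say that each lower bound is at most each upper bound.
\end{proof}

We identify an inner edge with the corresponding basis vector of $\R^E$.

\begin{lemma}\label{lem:tree}
Let $\Gamma$ be a trivalent tree with $q\geq6$ legs, labelled by $y$. Suppose that $a\geq b\geq0$, $\delta(y)\geq a$ and $\gamma(y)\geq a+b$.
\begin{itemize}
\item[(i)] For each inner edge $e$, the polytope $\Delta_\Gamma(y)$ contains a translate of $a[0,2e]$.
\item[(ii)] If inner edges $e_1,e_2,e_3$ meet at a vertex, and $T$ is formed from $v_i=2e_i$, then $\Delta_\Gamma(y)$ contains a translate of $bT+(a-b)[0,v_1]$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose a vertex carries two legs. Fixing the label $s$ of its third edge as in Lemma \ref{lem:merge} gives a slice of $\Delta_\Gamma(y)$. This slice is the polytope of a tree with one leg fewer.

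(i) As long as there are at least five legs, some vertex with two legs is not an endpoint of $e$. Merging with $c=a$, we reach the tree with four legs, labelled by two pairs $y',y''$. Its polytope is $[1-\od',\ev']\cap[1-\od'',\ev'']$. By \eqref{evod} and \eqref{concat} this interval has length at least $2a$.

(ii) As long as there are at least seven legs, some vertex with two legs is not an endpoint of any $e_i$. Merging with $c=a+b\leq2a$, we reach the tree with six legs, grouped in three pairs. Its polytope is $B\cap\cT$, where
$$B=\prod_{i=1}^3[1-\od_i,\ \ev_i]\subset[0,1]^3$$
is a box with sides at least $2a$. Put $o=(\frac12,\frac12,\frac12)$. Up to translation, our set is
$$Q=2b(\cT-o)+(a-b)[-e_1,e_1].$$
Let $B'$ be obtained from $B$ by shortening its three sides at both ends by $a$, $b$, $b$. Then $x+Q\subset B$ for $x\in B'$. Since $D_I(o)=\frac32$, the minimum of $D_I$ on $x+Q$ is $D_I(x)-a$ for $|I|$ odd. So we need a point $x\in B'$ with $D_I(x)\geq1+a$ for all four odd sets $I$.

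Each of these inequalities can be satisfied separately. Indeed, the maximum of $D_I$ on $B$ is $\sum_{i\in I}\od_i+\sum_{i\notin I}\ev_i$, which is at least $1+2(a+b)$ by \eqref{concat}. Hence
\begin{equation}\label{separately}
\max_{B'}D_I\geq1+2(a+b)-(a+2b)=1+a.
\end{equation}

Suppose they cannot be satisfied simultaneously. The convex set $B''=B'\cap[a,1-a]^3$ contains the center of $B$, and it is covered by the four open sets $\{D_I<1+a\}$. These are disjoint on $[a,1-a]^3$, since there $D_I+D_{I'}\geq2+2a$ for distinct odd $I,I'$. So $D_I<1+a$ on all of $B''$ for a single $I$. Let $x$ maximize $D_I$ on $B''$. The three summands of $D_I(x)$ are at least $a$, so each is less than $1-a$. Thus the cube $[a,1-a]^3$ does not prevent any summand from increasing, and $x$ maximizes $D_I$ on $B'$. This contradicts \eqref{separately}.
\end{proof}

\begin{proposition}\label{prop:lower} (Lower bound)
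The inequalities in Theorem \ref{theo:flat} are sufficient.
\end{proposition}

\begin{proof}
Choose $a>c_1$ and $b>c_2$ with $b\leq a\leq\delta(\kappa)$ and, if $g=0$, with $a+b\leq\gamma(\kappa)$. Let $q=n+2g\geq6$. Take a planar trivalent tree with $q$ legs in which three inner edges meet at some vertex. Number the legs cyclically, and join leg $i$ to leg $i+\lfloor q/2\rfloor$ for $1\leq i\leq g$. The resulting graph $\Gamma$ is dual to a pants decomposition of our surface. It has no loops, because legs at a common vertex are consecutive.

Given a spanning tree of $\Gamma$, put the label $\frac12$ on the $g$ inner edges outside it. The corresponding slice of $\Delta_\Gamma(\kappa)$ is the polytope of a tree whose $q$ legs are labelled by $y=(\kappa,\frac12,\dots,\frac12)$. We have $\delta(y)\geq a$. We also have $\gamma(y)\geq a+b$: for $g=0$ by our choice, and for $g\geq1$ because $\od(y)\geq1+(q-2)a\geq1+4a$.

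Every inner edge lies in a spanning tree, and the tree we started from is one of these. By Lemma \ref{lem:tree}, the polytope $\Delta_\Gamma(\kappa)$ satisfies the hypothesis of Theorem \ref{theo:toric} for the vectors $2e\in\Lambda$, $e\in E$. The result follows from Section \ref{sec:goldman}.
\end{proof}

\subsection{Upper bounds}
Write $\delta=\delta(\kappa)$ and $\gamma=\gamma(\kappa)$.

\begin{lemma}\label{lem:onepoint}
If $g\geq1$, or if $g=0$ and $\gamma>\delta$, then a very general point of $\N_g(\kappa)$ lies on a rational curve of area at most $\delta$.
\end{lemma}

\begin{proof}
After renumbering and elementary transformations we may assume $\kappa_1=\delta$. For $g=0$ we use an even number of them, so that $\deg\mathcal E=0$.

Consider the stack of parabolic bundles of fixed determinant, together with a subbundle $\mathcal L$ of given degree and given $J$, with $e(\mathcal L)=e$. The line bundle $\mathcal L$ contributes $g-1$ to its dimension. The extension contributes
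$$-\chi\Big(\mathcal{H}om(\mathcal E/\mathcal L,\mathcal L)\big(-\textstyle\sum_{j\notin J}y_j\big)\Big)=e+n+g-1.$$
The total is less than $3g-3+n$ if $e<g-1$. So at a very general point every subbundle has $e(\mathcal L)\geq g-1$.

If $g\geq1$, then \eqref{stability} gives
$$\sigma(\mathcal L)\geq g-1+n\delta\geq(2g-2+n)\delta>2\delta.$$
If $g=0$ and $e(\mathcal L)\geq0$, then $\sigma(\mathcal L)\geq n\delta>2\delta$. If $g=0$ and $e(\mathcal L)=-1$, then $|J|$ is odd and $\sigma(\mathcal L)\geq2\gamma>2\delta$.

Moving $l_1$ changes each $\sigma(\mathcal L)$ by at most $2\kappa_1=2\delta$. So the bundle stays stable as $l_1$ runs through $\mathbb P(\mathcal E_{y_1})$. In this family $l_1\cdot l_1=2$ and all other terms of \eqref{area} vanish, so its area is $\delta$.
\end{proof}

\begin{lemma}\label{lem:twopoints}
If $g=0$ and $\gamma<2\delta$, then a general pair of points of $\N_0(\kappa)$ lies on an irreducible rational curve of area at most $\gamma$.
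\end{lemma}

\begin{proof}
After an even number of elementary transformations, the minimum defining $\gamma$ is attained at $I=\{n\}$. So $2\gamma=\sum_{j<n}\kappa_j-\kappa_n$. Take $y_n=\infty$, $\mathcal E=\cO\oplus\cO$, $l_n=\infty$, and $l_j=x_j\in\C$ for $j<n$, not all equal. The isomorphism classes of these parabolic bundles form the space $\mathbb P(\C^{n-1}/\C)=\CP^{n-3}$.

A subbundle $\mathcal L$ of degree $-k$ is the graph of a map $f\colon\CP^1\to\CP^1$ of degree $k$. With $J'=\{1,\dots,n-1\}\setminus J$, formula \eqref{stability} reads
$$\tfrac12\sigma(\mathcal L)=k-\gamma+\sum_{j\in J'}\kappa_j-\begin{cases}\kappa_n&\text{if }n\in J,\\ 0&\text{if }n\notin J.\end{cases}$$
Suppose $\sigma(\mathcal L)\leq0$, and recall that $0<\gamma<2\delta\leq1$. If $n\notin J$, then $k=0$ and $|J'|\leq1$, so all but one of the $x_j$ coincide. If $n\in J$, then $k\neq0$, since $f\equiv\infty$ has $\sigma=2\gamma$. As $1-\kappa_n\geq\delta$, we must have $k=1$ and $J'=\emptyset$. So $x_j=f(y_j)$ for an affine map $f$.

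Hence at most $n$ points of $\CP^{n-3}$ are unstable. Their complement maps injectively, and so dominantly, to $\N_0(\kappa)$. The line through two general points avoids the unstable ones. Over this line the family is pulled back from $\cO\oplus\cO(1)$, with $l_j\cdot l_j=1$ for $j<n$ and $l_n\cdot l_n=-1$. By \eqref{area} its area is $\gamma$.
\end{proof}

\begin{proposition}\label{prop:upper} (Upper bound)
The inequalities in Theorem \ref{theo:flat} are necessary.
\end{proposition}

\begin{proof}
We apply Proposition \ref{prop:curves}. If $g\geq1$ or $\gamma>\delta$, Lemma \ref{lem:onepoint} gives $c_1<\delta$. This settles the case $g\geq1$. It also settles the case $g=0$, $\gamma\geq2\delta$, where $c_1+c_2<2\delta\leq\gamma$. If $g=0$ and $\gamma<2\delta$, Lemma \ref{lem:twopoints} gives $c_1+c_2<\gamma$. When $\gamma\leq\delta$, this implies $c_1<\delta$ as well.
\end{proof}

Propositions \ref{prop:lower} and \ref{prop:upper} prove Theorem \ref{theo:flat}.

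\begin{proof}[Proof of Theorem \ref{theo:polygons}]
The statement is invariant under rescaling $r$ and the capacities together. So we may assume that $\M(r)\cong\N_0(\kappa)$ for $\kappa=4\pi r$, and that $\sum\kappa_j<1$. Then $\kappa$ is generic and $\delta(\kappa)=4\pi\min r_j$. Moreover $D_I(\kappa)<2$ for $|I|=1$, while $D_I(\kappa)>2$ for $|I|\geq3$. Hence $\gamma(\kappa)=2\pi\min_j(\sum_{i\neq j}r_i-r_j)$, and Theorem \ref{theo:flat} applies.
\end{proof}

\section{Ball packings for closed surfaces}\label{sec:closed}

In this section we prove Theorem \ref{theo:closed}.

\subsection{Lower bounds}
Let $g\geq5$, and let $\Gamma$ be the edge graph of the prism over a $(g-1)$--gon. It has $g-1$ square side faces. Every edge lies on one of them, and each of them is disjoint from another one. Let $\Delta$ be the polytope of $\N_g$ from Section \ref{sec:goldman}.

Fix a square $Q$. Call a labelling {\bf adapted} to $Q$ if it is $\frac12$ on the edges of $Q$, takes values in $\{0,1\}$ elsewhere, and has the required parity at each vertex outside $Q$. The required parity is odd at the distinguished vertex and even at the others. Both tetrahedra contain the points $(\frac12,\frac12,0)$ and $(\frac12,\frac12,1)$ and their permutations, so adapted labellings lie in $\Delta$.

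Let $Q'$ be a square disjoint from $Q$. Any labels in $\{0,1\}$ on the edges of $Q'$ extend to a labelling adapted to $Q$. Indeed, parity determines the labels of the four edges leaving $Q'$. The graph left after deleting the vertices of $Q'$ is connected, so the remaining parity conditions can be solved along paths ending on $Q$.

Replacing $x_e$ by $1-x_e$ on the edges of $Q'$ gives another adapted labelling. The difference of the two lies in $\Lambda$ and has entries $\pm1$ on $Q'$, with arbitrary signs, and $0$ elsewhere. As $Q$ and $Q'$ vary, these vectors span $\R^E$. So Theorem \ref{theo:toric} applies with $a=1$ and $b=0$, and the Gromov width of $\N_g$ is at least $1$.

If $g\geq9$, there are four pairwise disjoint squares $Q,Q_1,Q_2,Q_3$. Start from one labelling adapted to $Q$ and make the replacement independently on $Q_1,Q_2,Q_3$. This gives a parallelepiped in $\Delta$ with edge vectors $v_1,v_2,v_3\in\Lambda$, and it contains a translate of $T$. Complete $v_1,v_2,v_3$ to a basis of $\R^E$ using the vectors found above. Theorem \ref{theo:toric} with $a=b=1$ now gives all the packings claimed.

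\subsection{Upper bounds}
For $g\geq3$ a general point of $\N_g$ lies on a Hecke curve, which is a rational curve of anticanonical degree $4$ \cite{NR78}. Since $c_1(\N_g)=4[\omega]$, this curve has area $1$. Proposition \ref{prop:curves}(i) gives $c_1<1$, and the proof is complete. \qed

\end{document}
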